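\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tv}{\textit{Tv}}
\newcommand{\wn}{\operatorname{wn}}
\newcommand{\st}{\operatorname{st}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Undecidability of the Topological Tverberg Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A continuous map from a simplicial complex to $\R^d$ is an \emph{almost $r$-embedding} if no $r$ pairwise disjoint faces have images with a common point. The topological Tverberg problem asks whether a given finite complex has such a map. Algorithms for this problem are known when the codimension is large. We prove that it is undecidable for $d$-dimensional complexes in $\R^d$, for every fixed $d\ge2$ and $r\ge4d+2$. In particular, it is undecidable in the plane for every $r\ge10$. We also prove that no algorithm approximates the least achievable multiplicity within a constant factor smaller than~2.
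\end{abstract}

\section{Introduction}

Let $K$ be a finite simplicial complex, and let $f\colon K\to\R^d$ be continuous. The \emph{multiplicity} $\mu(f)$ is the largest number of pairwise disjoint faces of $K$ whose images have a common point, and $\mu_d(K)$ is the least multiplicity of a map from $K$ to $\R^d$. A map of multiplicity less than $r$ is called an \emph{almost $r$-embedding}. We study the \emph{topological Tverberg problem} $\Tv(d,r)$: given a complex $K$, does it have an almost $r$-embedding in $\R^d$?

For graphs, $\Tv(2,2)$ is planarity testing, by the Hanani--Tutte theorem. For larger $r$, a negative instance is a Tverberg-type theorem: it says that every map of $K$ has an $r$-fold intersection of disjoint faces. To ask whether $\Tv(d,r)$ is decidable is thus to ask whether there is a general method for determining which theorems of this kind are true.

We prove the following for every $d\ge2$: (\emph{i}) if $r\ge4d+2$, then $\Tv(d,r)$ is r.e.-complete, and hence undecidable, already for $d$-dimensional complexes; (\emph{ii}) for these $r$, no computable function bounds the subdivision needed for a piecewise-linear almost $r$-embedding; (\emph{iii}) no algorithm approximates $\mu_d$ within a constant factor smaller than~2.

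Neither dimension can be lowered. A complex of dimension less than $d$ has multiplicity at most $d$ when placed in general position. And $\Tv(1,r)$ is decidable: making a map to $\R$ linear on each face can only shrink the images of the faces, after which only the order of the vertices matters.

\subsection{Tverberg-type theorems}

The topological Tverberg theorem states that the simplex of dimension $(d+1)(r-1)$ has no almost $r$-embedding in $\R^d$ when $r$ is a prime~\cite{BSS} or a prime power~\cite{Oz,Vo}. For other $r$, the statement fails in high dimensions~\cite{Fr}. The counterexamples rest on the work of Mabillard and Wagner~\cite{MW1}, who considered arbitrary complexes and asked when the usual equivariant obstruction is the only one.

That approach also yields algorithms. They are available for complexes of dimension $(r-1)k$ in $\R^{rk}$, where $k\ge2$ and $k+r\ge5$~\cite{MW1,AMSW}, and in the $r$-metastable range $rd\ge(r+1)\dim K+3$~\cite{MW2,Sk1,FV}. All of them need codimension at least~2. For $d$-dimensional complexes in $\R^d$ with $d\ge2$ and $r\ge3$, we know of no earlier algorithm or undecidability result, even in the plane.

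\subsection{Embeddings and drawings}

More is known about double points. Almost 2-embeddability is NP-hard in a range of dimensions~\cite{ST}. Piecewise-linear embeddability of $d$- and $(d-1)$-dimensional complexes in $\R^d$ is undecidable for $d\ge5$~\cite{MTW}. Further undecidability results in high dimensions were announced in~\cite{FWZ}; see~\cite{Sk2} for a discussion of their proof.

In low dimensions, by contrast, such problems have turned out to be decidable. This is so for embeddability in $\R^3$~\cite{MSTW}, and for drawing a graph in the plane so that prescribed pairs of edges are disjoint~\cite{SSS}. Our results show that decidability is lost, already in the plane, when higher multiplicities are considered.

\subsection{Constraints on connected regions}

Our starting point is a result of Kontchakov, Nenov, Pratt-Hartmann and Zakharyaschev~\cite{KNPZ}, who proved that finite systems of connectedness and non-contact constraints on polyhedra in $\R^d$ are undecidable for all $d\ge2$. They cover space by a few regions whose permitted contacts form a cycle. The global topology of $\R^d$ then unwinds this cycle into a tree of components, whose size is not bounded by the constraints and which can record a computation. Our argument is loosely analogous, with a complex in place of the cycle and a covering space in place of the tree.

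Two of their devices also have counterparts here. They force a separating curve by a nearly non-planar graph; we force a separating `fence' by a complex with many parallel copies of a sphere. They join the components of a region by thin auxiliary regions; in the same way, we let a single simplex cover arbitrarily many scattered cells.

The new difficulty is that we cannot write down constraints. The only one available forbids \emph{all} $r$-fold intersections of disjoint faces, and both covering and non-contact conditions have to be extracted from it.

We reduce from the word problem for groups, whereas~\cite{KNPZ} uses the Post correspondence problem. Encoding the contractibility of a loop by colourings of an unknown subdivision is familiar from distributed computing~\cite{GK}. The degree argument that produces the fence is in the spirit of the topological overlap and centre point theorems~\cite{Gr,Ka}. The proofs below use only the Novikov--Boone theorem and elementary algebraic topology.

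\subsection{Plan of the paper}

Sec.~\ref{sec:prelim} collects some basic facts, and recasts the word problem as a problem about colouring a part of $\R^d$. In Sec.~\ref{sec:force}, we construct a complex from a word $w$, and show that every map of low multiplicity yields such a colouring. In Sec.~\ref{sec:realize}, we construct a map of low multiplicity when $w$ is trivial. Sec.~\ref{sec:undec} derives the main results.

\section{Preliminaries}\label{sec:prelim}

From now on, $d\ge2$ is fixed, all maps are continuous, and homology has integer coefficients.

\subsection{Complexes and winding numbers}

We identify a complex with its underlying space. Faces are closed and non-empty, so two faces are disjoint just in case they have no common vertex. The \emph{carrier} of a point is the smallest face containing it. The \emph{open star} $\st(\sigma)$ of a face $\sigma$ consists of the points whose carriers include $\sigma$. The cone with apex $h$ over a complex $D$ is written $h*D$. A map on $h*D$ is the same thing as a homotopy from a map on $D$ to a constant map.

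Let $f$ map a complex to $\R^d$, and let $c$ be a $(d-1)$-cycle whose image misses a point $y$. The \emph{winding number} $\wn(c,y)$ is the class of $f(c)$ in $H_{d-1}(\R^d\setminus\{y\})=\Z$. It is additive in $c$ and locally constant in $y$, and it vanishes if $c$ bounds a chain whose image misses $y$.

Call a finite set of points of $\R^d$ \emph{generic} if all their coordinates are algebraically independent over the rationals. A generic set can be enlarged by a point from any non-empty open set.

\begin{lemma}\label{lma:generic}
For every generic set there is $\delta>0$ with the following property. Given $d+1$ pairwise disjoint non-empty subsets of at most $d$ points each, no point of $\R^d$ is within distance $\delta$ of all their affine hulls.
\end{lemma}
\begin{proof}
There are finitely many choices of subsets, so consider one. Enlarge each subset to $d$ points with new generic points, and take an affine function defining the hyperplane that it spans. The determinant of the coefficients of these $d+1$ functions may be taken to be an integer polynomial in the coordinates. This polynomial is non-zero, as the facets of a simplex show, and so its value is non-zero. The constant~1 is therefore a linear combination of the functions, and they cannot all be small at one point.
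\end{proof}

For a complex $D$ and a finite non-empty set $I$, the \emph{thickening} $D[I]$ has the vertices $(v,i)$, where $v$ is a vertex of $D$ and $i\in I$. Its faces are the sets of at most $d+1$ vertices whose first coordinates span a face of $D$; first coordinates may be repeated. Let $\pi\colon D[I]\to D$ be the projection.

\begin{lemma}\label{lma:thick}
The map $\pi$ induces isomorphisms of homotopy and homology in all degrees less than $d$.
\end{lemma}
\begin{proof}
Fix $i_0\in I$. If the bound on the size of faces is dropped, the map $(v,i)\mapsto(v,i_0)$ is linearly homotopic to the identity, so $\pi$ is a homotopy equivalence. Passing to the $d$-skeleton changes nothing in degrees less than $d$.
\end{proof}

\subsection{The word problem}

By the Novikov--Boone theorem, there is a finitely presented group $G$ for which the set of words $w$ with $w=1$ in $G$ is r.e.-complete; see~\cite[Ch.~12]{Ro}. We fix such a group.

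\begin{lemma}\label{lma:word}
From a word $w$, one can compute a connected $d$-dimensional complex $L$, containing the boundary $\partial\Delta$ of a $d$-simplex $\Delta$ as a subcomplex, with the following properties.
\begin{enumerate}
\item[(i)] If $w=1$, the inclusion $\partial\Delta\to L$ extends to a map $\Delta\to L$.
\item[(ii)] Suppose $w\ne1$. Let $W$ be a union of $d$-simplices of a triangulated cube in $\R^d$, and let $c$ be their sum, each taken with the standard orientation. If $\phi\colon W\to L$ sends the frontier of $W$ into $\partial\Delta$, then $\phi(\partial c)$ is zero in $H_{d-1}(\partial\Delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Add to the presentation of $G$ two generators $t,u$ and the relation $u=wtw^{-1}t^{-1}$. The resulting group is $G*\Z$. In it, $u$ is trivial if $w=1$, and has infinite order otherwise. Let $X$ be a triangulation of the presentation complex, and let $\gamma\subseteq X$ be the circle representing $u$. Let $S$ be a triangulated $(d-1)$-sphere with a vertex $s$. Form a complex $M$ by triangulating $\gamma\times S$ without new vertices and identifying $\gamma\times\{s\}$ with $\gamma\subseteq X$. Choose a $d$-face $\Delta$ of $\gamma\times S$, and obtain $L$ from $M$ by deleting the interior of $\Delta$.

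(\emph{i}) Let $b$ be the barycentre of $\Delta$, so that $M\setminus\{b\}$ deformation retracts onto $L$. The space $(\gamma\times S)\setminus\{b\}$ deformation retracts onto a wedge $\gamma\vee S$, and $\gamma$ is null-homotopic in $X$. Hence the inclusion of this space in $M\setminus\{b\}$ is homotopic to the projection onto $S$. The projection extends over $\Delta$, and so $\partial\Delta$ is null-homotopic in $L$.

(\emph{ii}) Projecting $\gamma\times S$ onto $\gamma$ gives a retraction $M\to X$. Let $\tilde M\to M$ be the pull-back of the universal cover of $X$. Since $u$ has infinite order, the preimage of $\gamma\times S$ is a disjoint union of cylinders $\R\times S$. In each cylinder, every $(d-1)$-face not in the line $\R\times\{s\}$ belongs to exactly two $d$-faces of $\tilde M$, and all the $d$-faces of the cylinder are linked through such faces. The coefficients of a simplicial $d$-cycle thus have constant absolute value on each cylinder. Cycles are finite, so these coefficients vanish. Now every map $S^d\to M$ lifts to $\tilde M$, because $S^d$ is simply connected. It therefore sends the fundamental class to zero in $H_d(M,L)$.

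Regard $S^d$ as $\R^d\cup\{\infty\}$. By Tietze's theorem, $\phi$ extends to a map $S^d\to M$ sending the closure of the complement of $W$ into $\Delta$. Under the isomorphism $H_d(M,L)\cong H_{d-1}(\partial\Delta)$, the image of the fundamental class is $-\phi(\partial c)$.
\end{proof}

\section{Forcing a pattern of regions}\label{sec:force}

In this section, we construct from a word $w$ and an integer $a\ge1$ a $d$-dimensional complex $K=K_{w,a}$. We then prove that $\mu_d(K)\ge2a$ unless $w=1$. Let $L$ and $\Delta$ be as in Lemma~\ref{lma:word}.

We first express nearness in $L$ by the size of a union of finite sets. Take an iterated barycentric subdivision $L'$ of $L$ so fine that, for each vertex $v$ of $L'$, the closed stars of $v$ and its neighbours lie together in the open star of some vertex of $L$. Write $\xi_v$ for the barycentric coordinates of a point $\xi$ with respect to $L'$.

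A \emph{hub} is a pair $h=(v,j)$, where $v$ is a vertex of $L'$ and $1\le j\le a$. A \emph{state} is a point $x\in L$ whose coordinates $x_v$ are all multiples of $1/a$. Define
\[
U_{(v,j)}=\{\xi\in L\mid a\xi_v>j-1\},\qquad
A(x)=\{(v,j)\mid 1\le j\le ax_v\},
\]
and let $U(x)=\bigcap_{h\in A(x)}U_h$. Thus $A(x)$ has exactly $a$ elements, and $U(x)$ is an open neighbourhood of $x$.

\begin{lemma}\label{lma:hubs}
(i) Each point of $L$ lies in at most $a+d$ of the sets $U_h$.
(ii) The sets $U(x)$ cover $L$.
(iii) For every set $T$ of fewer than $2a$ hubs, there is a vertex of $L$ whose open star includes $U(x)$ for all states $x$ with $A(x)\subseteq T$.
\end{lemma}
\begin{proof}
A point $\xi$ lies in exactly $\sum_v\lceil a\xi_v\rceil$ of the sets $U_h$. At most $d+1$ terms are non-zero, so the sum is at least $a$ and less than $a+d+1$. This gives (\emph{i}). For (\emph{ii}), choose integers $0\le k_v\le\lceil a\xi_v\rceil$ with sum $a$. The state $x$ with $x_v=k_v/a$ then satisfies $\xi\in U(x)$.

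For (\emph{iii}), we may assume that $A(x')\subseteq T$ for some state $x'$. Fix a vertex $v'$ of its carrier in $L'$. If $A(x)\subseteq T$, then $A(x)$ and $A(x')$ share a hub $(v,j)$, since $|T|<2a$. Thus $v$ is equal or adjacent to $v'$, and $U(x)$ lies in the star of $v$ in $L'$. The claim follows from the choice of $L'$.
\end{proof}

Next, take an iterated barycentric subdivision $\Sigma$ of $\partial\Delta$ in which every face $\sigma$ lies in $U(x_\sigma)$ for some state $x_\sigma$, and fix these states. We also require $\Sigma$ to have at least as many facets as there are states. Let $I$ be a set of $2a(d+1)3^d$ \emph{indices}. We call the thickening $\Sigma[I]$ the \emph{frame}. It contains a copy $\Sigma^i$ of $\Sigma$ for each $i\in I$.

To each $\Sigma^i$ we attach a triangulated $d$-ball $D^i$ with boundary $\Sigma^i$, called a \emph{sheet}. Different sheets are disjoint, and each consists of two parts.
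\begin{itemize}
\item The \emph{collar} $C^i$ is a copy of $\Sigma\times[0,1]$, with the usual product triangulation given by an ordering of the vertices. Its outer end is $\Sigma^i$, and its inner end is denoted by $\Lambda^i$.
\item The \emph{core} $E^i$ is a subdivision of the cone over $\Lambda^i$, leaving $\Lambda^i$ intact. In its interior it has pairwise disjoint $d$-faces $\eta^i_x$, one for each state $x$.
\end{itemize}
To obtain the core, choose a different $d$-face of the cone for each state, and replace it by a smaller concentric simplex surrounded by a triangulated collar.

Let $P$ be the union of the frame and the collars $C^i$, and let $Y$ be the union of $P$ and the cores. The projection of the frame extends to a simplicial map $\pi\colon P\to\Sigma$. Every vertex of $Y$ lies in exactly one sheet $D^i$, and we call $i$ its index.

Some of the $d$-faces of $Y$ are now declared to be \emph{holes}, and each hole is given a state. Every $d$-face $\eta$ of $P$ is a hole, with state $x_{\pi(\eta)}$. Every face $\eta^i_x$ is a hole, with state $x$. The complex $K$ is obtained from $Y$ as follows: delete the interiors of all holes, add the hubs as new vertices, and add the cone
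\[
h*\partial\eta\qquad\text{whenever $\eta$ is a hole with state $x$ and $h\in A(x)$.}
\]
Thus each hole is filled in $a$ different ways, and the same hub serves many holes. The complex $K$ has dimension $d$, each of its faces contains at most one hub, and it can be computed from $w$ and $a$.

Informally, the frame forces the sheets to cover a common part of $\R^d$. There are so many sheets that most of them must cover any given point with their holes. Holes with distant states would bring $2a$ hubs over that point, so the states divide this part of space into regions whose contacts follow $L$.

\begin{theorem}\label{theo:force}
If $\mu_d(K_{w,a})<2a$, then $w=1$.
\end{theorem}
\begin{proof}
Let $f\colon K\to\R^d$ have multiplicity less than $2a$, and let $Q$ be a cube containing $f(K)$ in its interior. We argue in four stages.

\medskip\noindent\textbf{Stage 1.}
We colour $Q$ by vertices of $L$. For each $y\in Q$, take a maximal family of pairwise disjoint faces whose images contain $y$, and let $V(y)$ be the set of their vertices. By maximality, the image of any face avoiding $V(y)$ misses $y$. Hence $y$ has a neighbourhood missed by the images of all such faces.

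Divide $Q$ into a grid of cubes and triangulate it without new vertices, so finely that the closed star of each vertex $z$ lies in one of these neighbourhoods. Split the corresponding set $V(y)$ into its hubs and its other vertices. Let $T_z$ be the set of the former, and $I_z$ the set of indices of the latter. Then
\[
|T_z|<2a,\qquad |I_z|<2a(d+1).
\]
Let $\phi(z)$ be a vertex of $L$ given by Lemma~\ref{lma:hubs}(\emph{iii}) for $T_z$.

For a simplex $\tau$ of $Q$, let $I(\tau)$ be the union of the sets $I_z$ over its vertices. Say that $\tau$ \emph{admits} a state $x$ if $A(x)\subseteq T_z$ for every vertex $z$ of $\tau$. In that case the non-empty set $U(x)$ lies in the open star of each $\phi(z)$, so
\begin{equation}\label{eq:admit}
\phi(\tau)\text{ is a face of }L,\quad\text{and}\quad U(x)\subseteq\st(\phi(\tau)).
\end{equation}

Let $y\in\tau$, and let $\eta$ be a face of $Y$ with no index in $I(\tau)$. We have:
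\begin{enumerate}
\item[(a)] if $\eta$ is not a hole, then $y\notin f(\eta)$;
\item[(b)] if $\eta$ is a hole with state $x$, and $\wn(\partial\eta,y)\ne0$, then $\tau$ admits $x$.
\end{enumerate}
The first statement holds by the choice of the triangulation. For the second, suppose that $h\in A(x)\setminus T_z$ for a vertex $z$ of $\tau$. The cone $h*\partial\eta$ avoids the set of vertices chosen for $z$. Its image therefore misses $y$, and the winding number is zero.

\medskip\noindent\textbf{Stage 2.}
Define the \emph{fence} $F$ to be the subcomplex of $Q$ formed by the simplices that admit $x_\sigma$ for some face $\sigma$ of $\Sigma$. Recall that $\sigma\subseteq U(x_\sigma)\cap\partial\Delta$. By~\eqref{eq:admit}, $\phi$ defines a simplicial map from $F$ to $\partial\Delta$.

For each simplex $\tau$ of $Q$, define a subcomplex $Z(\tau)$ of $\Sigma$ by
\[
Z(\tau)=\begin{cases}\partial\Delta\setminus\st(\phi(\tau))&\text{if }\tau\in F,\\ \partial\Delta&\text{otherwise.}\end{cases}
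\]
In the first case $Z(\tau)$ is contractible, being a cone with apex any vertex of $\Delta$ outside $\phi(\tau)$. Moreover, $\tau'\subseteq\tau$ implies $Z(\tau')\subseteq Z(\tau)$.

Let $y\in\tau$, and consider the part $Z(\tau)[I\setminus I(\tau)]$ of the frame. By~(a), the image of its $(d-1)$-skeleton misses $\tau$. Each of its $d$-faces $\eta$ satisfies $\wn(\partial\eta,y)=0$. Indeed, otherwise $\tau$ would admit $x_\sigma$ for $\sigma=\pi(\eta)$, by~(b). We would then have $\tau\in F$ and $\sigma\subseteq\st(\phi(\tau))$, whereas $\sigma\subseteq Z(\tau)$.

The winding number of a $(d-1)$-cycle $c$ in this skeleton thus depends only on its homology class in $Z(\tau)[I\setminus I(\tau)]$. By Lemma~\ref{lma:thick}, there are integers $\omega(\tau)$, for $\tau\notin F$, such that
\begin{equation}\label{eq:wn}
\wn(c,y)=\begin{cases}0&\text{if }\tau\in F,\\ \omega(\tau)\deg\pi(c)&\text{otherwise.}\end{cases}
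\end{equation}
Here $\deg$ denotes the class in $H_{d-1}(\partial\Delta)=\Z$.

In particular, $\omega(\tau)=\wn(\Sigma^i,y)$ for all $i\notin I(\tau)$ and $y\in\tau$. It follows that $\omega$ agrees on a simplex and on any of its faces outside $F$. So $\omega$ is constant on each component of $Q\setminus F$. It is zero on any component meeting $\partial Q$.

Suppose $\omega(\tau)\ne0$, and pick $i\notin I(\tau)$. The cycle $\Sigma^i$ is the sum of the oriented boundaries of the $d$-faces of $D^i$, so one of these has non-zero winding number about $y$. By~(a) that face is a hole, and by~(b) its state is admitted by $\tau$. Hence
\begin{equation}\label{eq:inside}
\omega(\tau)\ne0\quad\text{implies that $\phi(\tau)$ is a face of $L$.}
\end{equation}

\medskip\noindent\textbf{Stage 3.}
We now show that the fence encloses such simplices. Let $J(\tau)$ be the union of the sets $I_z$ over all vertices $z$ lying in a common simplex with $\tau$. There are at most $3^d$ such vertices, so $I(\tau)\subseteq J(\tau)\ne I$. Let $\Gamma(\tau)$ be the $(d-1)$-skeleton of $Z(\tau)[I\setminus J(\tau)]$.

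This is a subcomplex of $K$, and it is $(d-2)$-connected by Lemma~\ref{lma:thick}. If $\tau'\subseteq\tau$, then $J(\tau')\supseteq J(\tau)$, whence $\Gamma(\tau')\subseteq\Gamma(\tau)$. By induction on the dimension of simplices, we can therefore define a map $g$ from the $(d-1)$-skeleton of $Q$ to $K$ such that $g(\tau)\subseteq\Gamma(\tau)$ for every simplex $\tau$ of that skeleton.

Consider the map $y\mapsto f(g(y))-y$ on this skeleton. If $\tau$ is a $d$-simplex, $f(g(\partial\tau))$ misses the convex set $\tau$. So the map has no zeros, and its degree on $\partial\tau$ is the winding number of $g(\partial\tau)$ about any point of $\tau$. Its degree on $\partial Q$ is $(-1)^d$, since $f(K)$ lies in the interior of $Q$. Summing over the $d$-simplices and applying~\eqref{eq:wn}, we obtain
\[
\sum_{\tau\notin F,\ \dim\tau=d}\omega(\tau)\deg\pi g(\partial\tau)=(-1)^d .
\]

Group the terms by the components of $Q\setminus F$. Some component $O$ makes a non-zero contribution. Let $c$ be the sum of the oriented $d$-simplices with interiors in $O$, and let $W$ be their union. Then $\omega$ is non-zero on $O$, and
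\begin{equation}\label{eq:degree}
\deg\pi g(\partial c)\ne0 .
\end{equation}

\medskip\noindent\textbf{Stage 4.}
By~\eqref{eq:inside}, $\phi$ defines a simplicial map $W\to L$. Since $O$ misses $\partial Q$, the frontier of $W$ lies in $F$, and $\phi$ sends it into $\partial\Delta$.

Let $y$ be a point of this frontier, with carrier $\tau$. Then $\phi(y)\in\st(\phi(\tau))$, whereas $\pi g(y)\in Z(\tau)$. So $\phi$ and $\pi g$ agree nowhere on the frontier. If two maps into a sphere agree nowhere, each is homotopic to the composite of the other with the antipodal map. Thus~\eqref{eq:degree} gives $\deg\phi(\partial c)\ne0$, and Lemma~\ref{lma:word}(\emph{ii}) shows that $w=1$.
\end{proof}

\section{Realizing the pattern with connected faces}\label{sec:realize}

Suppose now that $w=1$. A null-homotopy of $\partial\Delta$ may visit a state arbitrarily often, but each core has only one hole with that state. We stretch this hole over all the places where it is needed, joining them by thin corridors. The corridors of different sheets can be put in general position, so that at most $d$ of them meet at any point.

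\begin{theorem}\label{theo:realize}
If $w=1$, then $\mu_d(K_{w,a})\le a+2d$.
\end{theorem}
\begin{proof}
Identify $\Delta$ with a simplex in $\R^d$ having the origin in its interior. By Lemma~\ref{lma:word}(\emph{i}), there is a map $\psi\colon\Delta\to L$ that is the identity on $\partial\Delta$. We may assume that every state is the image of an interior point: make $\psi$ constant on a small ball, and let it run radially in that ball along a path through all the states. Extend $\psi$ to $\R^d$ by a retraction onto $\Delta$, and put
\[
N_h=\psi^{-1}(U_h),\qquad N(x)=\psi^{-1}(U(x)).
\]
By Lemma~\ref{lma:hubs}, the open sets $N(x)$ cover $\R^d$, and each point lies in at most $a+d$ of the sets $N_h$.

For a hub $h=(v,j)$, let $\Sigma_h$ be the union of the faces $\sigma$ of $\Sigma$ with $h\in A(x_\sigma)$. Then $\Sigma_h\subseteq U_h\cap\partial\Delta\subseteq N_h$. Also $\Sigma_h\ne\Sigma$, because $U_h$ contains no vertex of $L'$ other than $v$. Choose $\varepsilon>0$ such that the $\varepsilon$-neighbourhood of each $\Sigma_h$ lies in $N_h$.

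We construct $f\colon K\to\R^d$ in three stages, and estimate its multiplicity in a fourth. All the points called generic below are distinct members of one generic set.

\medskip\noindent\textbf{Stage 1.}
We place the frame and the collars, and select the generic points. Map each $\Sigma^i$ to $\partial\Delta$ by $\pi$, and each $\Lambda^i$ to a slightly smaller homothetic copy of $\partial\Delta$. The linear extension embeds each collar as the shell between these two spheres. Perturb all the vertices of $P$ to generic points, and let $f$ be linear on the faces of $P$.

If the shell is thin and the perturbation is small enough, the following hold. The map $f$ differs from $\pi$ by less than $\varepsilon$. It embeds each collar $C^i$. The sphere $f(\Lambda^i)$ bounds a star-shaped ball $B^i$ with $B^i\cap f(C^i)=f(\Lambda^i)$. Finally, the interior of $B^i$ meets every set $N(x)$.

Let $H^i$ consist of the hyperplanes spanned by the facets of $f(\Lambda^i)$, together with hyperplanes that are spanned by new generic points and approximate a fine grid. They cut $B^i$ into closed convex \emph{cells}. If the grid is fine enough, we can assign to each cell a state $x$ such that the cell lies in $N(x)$, and in such a way that every state is used. Mark an interior point of each cell. For each state $x$, let $m^i_x$ be the mark of one of the cells assigned $x$, and choose an open ball $O^i_x\subseteq N(x)$ around it.

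Each hub $h$ receives its own generic points: a point $f(h)$, a point $v^h$ at distance less than $\varepsilon$ from each vertex $v$ of $\Sigma$, and a point in each ball $O^i_x$. Let $\Theta_h$ be the union of the affine hulls of all sets of at most $d$ of these points. The generic set is now complete; let $\delta$ be given by Lemma~\ref{lma:generic}.

\medskip\noindent\textbf{Stage 2.}
We place the cores. We claim that there is a homeomorphism $e^i\colon E^i\to B^i$ that agrees with $f$ on $\Lambda^i$, sends the barycentre of each $\eta^i_x$ to $m^i_x$, and has the following property:
\begin{enumerate}
\item[(c)] if $y\in B^i$ is farther than $\delta$ from every hyperplane of $H^i$, then, for some state $x$, the point $y$ lies both in $N(x)$ and in the interior of $e^i(\eta^i_x)$.
\end{enumerate}
Begin with the radial extension of $f|\Lambda^i$. Since $d\ge2$, a homeomorphism of $B^i$ fixing the boundary can take any finite tuple of distinct interior points to any other of the same length. So we can arrange that the barycentres have the required images, and that the mark of every cell assigned $x$ is interior to the image of $\eta^i_x$. The interior of this image then includes a small neighbourhood of the mark.

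Now compose with a homeomorphism that acts radially from the mark in each cell and fixes the boundary of the cell. Choose it to stretch the small neighbourhood over all points of the cell farther than $\delta$ from its boundary. This secures~(c). Put $f=e^i$ on $E^i\cap K$.

\medskip\noindent\textbf{Stage 3.}
We place the cones. For a hub $h$, let $P_h$ be the union of the boundaries of those holes in $P$ that are filled from $h$. Then $\pi(P_h)\subseteq\Sigma_h$. The link of $h$ in $K$ is the disjoint union of $P_h$ and the spheres $\partial\eta^i_x$ with $h\in A(x)$. We may therefore treat the cones over these parts separately.

Within $N_h$, the map $f|P_h$ is linearly homotopic to $\pi$. Since $\Sigma_h$ is a proper subcomplex of a $(d-1)$-sphere, it collapses into its $(d-2)$-skeleton: as long as a facet remains, some remaining facet is adjacent to a missing one. Follow this collapse, and then move each vertex $v$ to $v^h$, still within $N_h$. Finally, contract linearly to $f(h)$; this takes place within $\Theta_h$. We have extended $f$ so that
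\begin{equation}\label{eq:cone}
f(h*P_h)\subseteq N_h\cup\Theta_h .
\end{equation}

For $h\in A(x)$, identify $h*\partial\eta^i_x$ linearly with $\eta^i_x$ by sending $h$ to the barycentre. Take a small concentric copy of $\eta^i_x$ whose image under $e^i$ lies in $O^i_x$. Outside that copy, put $f=e^i$. Inside it, first contract the image of its boundary within $O^i_x$ to the generic point of $h$ in that ball, and then run along the segment to $f(h)$. The small copy is thereby mapped into $N_h\cup\Theta_h$. This completes the definition of $f$.

\medskip\noindent\textbf{Stage 4.}
Consider a family of pairwise disjoint faces of $K$ whose images contain a point $y$. At most $a+d$ of them contain a hub $h$ with $y\in N_h$; discard these. To each remaining face $\sigma$, we assign a non-empty set of at most $d$ generic points whose affine hull is within $\delta$ of $y$. There are three cases.

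\begin{enumerate}
\item The face $\sigma$ contains a hub $h$ with $y\in\Theta_h$. Assign a set of at most $d$ generic points of $h$ whose affine hull contains $y$.
\item The face $\sigma$ lies in $P$. It has at most $d$ vertices, since all $d$-faces of $P$ are holes. Assign their images.
\item Neither of these applies. By~\eqref{eq:cone}, for some $i$, either $\sigma$ is a face of $E^i$, or it contains a hub $h$ and lies in a cone $h*\partial\eta^i_x$. In the latter situation $y\notin N_h\cup\Theta_h$, so $y$ comes from outside the small copy. In both situations, $y=e^i(t)$ for a point $t$ that is not the barycentre of a hole. Moreover, either $t$ is interior to no hole, or $t\in\eta^i_x$ and $y\notin N(x)$. By~(c), $y$ is within $\delta$ of a hyperplane of $H^i$. Assign the $d$ generic points that span it.
\end{enumerate}

We check that the assigned sets are pairwise disjoint. This is clear for the first two cases, so let $\sigma$ fall under the third. Subdivide $E^i$ by starring each hole at its barycentre. The carrier of $t$ in this subdivision contains a vertex $v$ of $E^i$, and every such vertex belongs to $\sigma$. As $t$ is determined by $y$ and $i$, at most one face of our family falls under the third case for each $i$.

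The set assigned to $\sigma$ consists of points used only for $H^i$, or of images of vertices of $\Lambda^i$. It can therefore meet another assigned set only if the family contains a face $\sigma'$ of $P$ with a vertex in $\Lambda^i$. Such a face lies in $C^i$, so $y\in f(C^i)\cap B^i=f(\Lambda^i)$. The collar is embedded, and hence $\sigma'$ contains $t$ and its carrier. But then $\sigma$ and $\sigma'$ share $v$, which is impossible.

By Lemma~\ref{lma:generic}, at most $d$ faces remain. The family thus has at most $a+2d$ members.
\end{proof}

\section{Undecidability}\label{sec:undec}

Theorems~\ref{theo:force} and~\ref{theo:realize} together state that
\begin{equation}\label{eq:gap}
\mu_d(K_{w,a})\le a+2d\ \text{ if }w=1,\qquad
\mu_d(K_{w,a})\ge2a\ \text{ if }w\ne1 .
\end{equation}

\begin{theorem}\label{theo:main}
For all $d\ge2$ and $r\ge4d+2$, the problem $\Tv(d,r)$ is r.e.-complete, even when restricted to $d$-dimensional complexes.
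\end{theorem}
\begin{proof}
Put $a=\lceil r/2\rceil$, so that $a+2d<r\le2a$. By~\eqref{eq:gap}, $K_{w,a}$ has an almost $r$-embedding in $\R^d$ if and only if $w=1$. This proves hardness.

For the upper bound, compactness shows that any map sufficiently close to an almost $r$-embedding is again one. So, if $K$ has an almost $r$-embedding, it has one that is linear on some iterated barycentric subdivision and has rational vertices. Such maps can be enumerated, and each can be tested by linear programming.
\end{proof}

\begin{corollary}
Let $d\ge2$ and $r\ge4d+2$. There is no computable function $b$ such that every $d$-dimensional complex with $n$ faces that has an almost $r$-embedding in $\R^d$ has one that is linear on its $b(n)$th barycentric subdivision.
\end{corollary}
\begin{proof}
The existence of an almost $r$-embedding linear on a given subdivision is a first-order statement about the real field, and so is decidable by Tarski's theorem. Such a function would therefore contradict Theorem~\ref{theo:main}.
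\end{proof}

\begin{corollary}
Let $d\ge2$ and $1\le\lambda<2$. No algorithm computes, for every $d$-dimensional complex $K$, an integer between $\mu_d(K)$ and $\lambda\mu_d(K)$.
\end{corollary}
\begin{proof}
Fix $a$ with $\lambda(a+2d)<2a$. By~\eqref{eq:gap}, the output for $K_{w,a}$ would be less than $2a$ just in case $w=1$.
\end{proof}

For $r\ge4d+2$, the picture is thus complete: almost $r$-embeddability of $k$-dimensional complexes in $\R^d$ is decidable if $k<d$ or $d=1$, and undecidable otherwise. (For $k>d$, add a disjoint $k$-simplex to $K_{w,a}$ if that simplex has an almost $r$-embedding; if it has none, no complex of dimension exactly $k$ has one, and the statement should be read for complexes of dimension \emph{at most} $k$.) Our construction does not settle $\Tv(d,r)$ for $d\ge2$ and $2\le r\le4d+1$, and it has no bearing on individual instances such as the simplex.

\end{document}
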